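\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Coro}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bD}{\mathbf D}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Tail entropy and the SPR property for almost every finitely smooth surface diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
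Let $r>1$ be a real number. We prove that almost every orientation-preserving $C^r$ diffeomorphism of a closed surface, in the sense of prevalence, has zero tail entropy, and is strongly positively recurrent as soon as its topological entropy is positive. It then has a finite, non-zero number of ergodic measures of maximal entropy, each exponentially mixing up to a period. The latter conclusions were known for $C^\infty$ diffeomorphisms, and for $C^r$ diffeomorphisms whose entropy exceeds Yomdin's error term. Below that threshold they fail for some diffeomorphisms.
\end{abstract}

\tableofcontents

\section{Introduction}

The entropy theory of general surface diffeomorphisms rests on Yomdin's estimates \cite{Yom87}. They imply that a $C^\infty$ map has a measure of maximal entropy (MME), by Newhouse \cite{New89}, and that its tail entropy vanishes, by Buzzi \cite{Buz97}. For $C^\infty$ surface diffeomorphisms with positive entropy, Buzzi-Crovisier-Sarig proved that there are finitely many ergodic MMEs \cite{BCS22}. They later established strong positive recurrence (SPR), which gives exponential mixing \cite{BCS22I,BCS25}. Burguet-Luo-Yang \cite{BLY25} found an effective form of the SPR property, by showing that large entropy forces long invariant manifolds on a set of large measure.

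In class $C^r$, Yomdin's estimates carry an error $\lambda(f)/r$, where $\lambda(f)$ is the exponential growth rate of $\|Df^{n}\|_{\sup}$ or of $\|Df^{-n}\|_{\sup}$. Existence of MMEs, their finiteness and the SPR property are known when $h_{\rm top}(f)>\lambda(f)/r$; see \cite{BCS22,Bur24,BuLY24,BCS25}. When $r$ is close to $1$, this hypothesis is very restrictive. Without it, Lin-Tian \cite{LT26} recently proved that a transitive diffeomorphism with positive entropy has at most one MME. But there may be none \cite{Buz14}. Moreover, for integers $r\ge 2$, Downarowicz-Newhouse \cite{DN05} showed that the tail entropy is positive on a residual subset of a non-empty open set.

This paper shows that these failures have probability zero. Three features of the result are worth noting.
\begin{itemize}
\item It holds for every real $r>1$, with no entropy threshold and no hyperbolicity or dissipation assumption.
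\item Nothing is smoothed. We add a random $C^r$ perturbation to an arbitrary $C^r$ map, for instance to one of the counterexamples above.
\item We use no reparametrization lemma. It is replaced by a probabilistic bound on the number of intersections between a line and the iterate of another line inside a Bowen ball.
\end{itemize}

\subsection{Almost every diffeomorphism}

Let $M\subset\RR^3$ be a closed connected oriented smooth surface, and let $\pi$ be the nearest point projection from a tubular neighborhood onto $M$. Fix $1<r<\infty$; for non-integer $r$, $C^r$ is the usual H\"older class. Let $\mathcal O^r\subset C^r(M,\RR^3)$ be the open set of maps $F$ such that $\pi\circ F$ is defined and is an orientation-preserving diffeomorphism. It contains all the orientation-preserving $C^r$ diffeomorphisms of $M$.

Fix a smooth function $\psi:\RR^3\to[0,1]$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. (All balls are closed.) For $a=(j_a,c_a)$ with $j_a\ge1$ and $c_a\in2^{-j_a}\ZZ^3$, put
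$$\delta_a=2^{-j_a},\qquad \psi_a(x)=\psi\big((x-c_a)/\delta_a\big),\qquad S_a=B(c_a,3\delta_a).$$
We keep only the indices for which $S_a$ meets $M$. Let the coefficients $\omega_a$ be independent and uniformly distributed in $[-1,1]^3$, and set
$$W_\omega=\sum_a j_a^{-2}\,\delta_a^{\,r}\,\psi_a\,\omega_a .$$
The sum of the terms with $j_a=j$ has $C^r$ norm $O(j^{-2})$. So the law of $W_\omega$ is a compactly supported probability measure on $C^r(M,\RR^3)$.

\begin{Definition}\label{Def:ae}
A property holds for \emph{almost every $f\in{\rm Diff}^r_+(M)$} if, for \emph{every} $F\in C^r(M,\RR^3)$, it holds for $f_\omega:=\pi\circ(F+W_\omega)$ for almost every $\omega$ such that $F+W_\omega\in\mathcal O^r$.
\end{Definition}

This is prevalence in the sense of Hunt-Sauer-Yorke \cite{HSY92}, with an explicit transverse measure. The proofs do not change if $W_\omega$ is multiplied by a small positive constant.

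\subsection{Tail entropy and volume growth}

The tail entropy $h^*(f,\eps)$ at scale $\eps$ is recalled in Section \ref{SEC:entropy}.

\begin{theoremalph}\label{Thm:tail}
There is an absolute constant $\theta>0$ such that, for every $r>1$, almost every $f\in{\rm Diff}^r_+(M)$ satisfies
$$h^*(f,\eps)=O\big(|\log\eps|^{-\theta}\big)\qquad\text{as }\eps\to0.$$
In particular, $f$ is asymptotically $h$-expansive.
\end{theoremalph}

For such $f$, the metric entropy is upper semi-continuous \cite{Mis76}, so every continuous potential has an equilibrium measure. Also, $f$ has a principal symbolic extension \cite{BFF02}.

The error term also disappears from the volume growth. The next formula is due to Kozlovski \cite{Koz98} for $r=\infty$, and to Zang \cite{Zan26} when $h_{\rm top}(f)\ge\lambda(f)/r$.

\begin{theoremalph}\label{Thm:volume}
For every $r>1$ and almost every $f\in{\rm Diff}^r_+(M)$,
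$$h_{\rm top}(f)=\lim_{N\to\infty}\frac1N\log\int_M\big(1+\|D_xf^N\|\big)\,{\rm d}x.$$
\end{theoremalph}

\subsection{The SPR property}

\begin{theoremalph}\label{Thm:SPR}
For every $r>1$, almost every $f\in{\rm Diff}^r_+(M)$ either has zero topological entropy or is SPR.
\end{theoremalph}

The properties of SPR diffeomorphisms \cite[Theorems C and E]{BCS25}, together with \cite{LT26} for uniqueness, give the following.

\begin{Coro}
Let $r>1$. For almost every $f\in{\rm Diff}^r_+(M)$ with $h_{\rm top}(f)>0$, the set of ergodic MMEs is non-empty and finite. It has exactly one element if $f$ is transitive. For H\"older observables, each ergodic MME has exponential decay of correlations up to a period, and satisfies the almost sure invariance principle.
\end{Coro}

\subsection{Outline of the proofs}

We count the orbit segments that go from one line to another inside a thin tube. As in Yomdin's theory, we replace $f$ by its Taylor polynomials. The remainders have the same size as the random terms of that scale, up to logarithmic factors. Hence the expected number of solutions hardly increases from one scale to the next.

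The difficulty, familiar from the work of Kaloshin-Hunt on periodic points \cite{KH07}, is that an orbit can return very close to itself. Several equations then share one random coefficient. Two facts overcome this. First, the polynomial equations define an almost Lagrangian variety, so each close return removes as many unknowns as equations. Second, since $f$ preserves the orientation, the passages that share a coefficient all respond to it with the same sign.

An independence argument turns this first moment bound into a bound for all tubes at once, which gives Theorems \ref{Thm:tail} and \ref{Thm:volume}. For Theorem \ref{Thm:SPR}, we show that long orbit segments with an almost conformal derivative carry less than the full entropy. They play the role of the neutral blocks of \cite{BCS22I}.

\section{Preliminaries}

\subsection{Conventions}

Put $\alpha=\min\{r-1,1\}$ and fix $F$. The set $\{\omega:F+W_\omega\in\mathcal O^r\}$ is a countable union of compact boxes, each restricting only finitely many coefficients. We work in one such box. Thus the maps $f_\omega^{\pm1}$ have uniformly bounded $C^r$ norms, and the coefficients with small $\delta_a$ are unrestricted.

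The letter $C$ denotes constants that depend only on this box, $F$, $M$ and $r$, and may change from line to line. Distances on $M$ are measured in $\RR^3$. We let $\Lambda\ge e$ be a Lipschitz constant for all the maps $f_\omega^{\pm1}$.

Suppose that, among the indices $a$ with $x\in S_a$, the sequences $\omega$ and $\omega'$ differ only for $\delta_a\le\ell$. Then
\begin{equation}\label{eq:bumps}
|f_\omega(x)-f_{\omega'}(x)|\le C\ell^{r},\qquad \|D_xf_\omega-D_xf_{\omega'}\|\le C\ell^{r-1}.
\end{equation}
Some events below are projections of Borel sets, so we use the completed probability measure.

\subsection{Entropy and the SPR property}\label{SEC:entropy}

For an interval $I\subset\ZZ$, let $d_I(x,y)=\max_{t\in I}|f^t(x)-f^t(y)|$. The Bowen ball $B_N(x,\eps)$ is the ball for $d_{[0,N]}$. Let ${\rm cov}_N(E,\varsigma)$ be the least number of Bowen balls of radius $\varsigma$ that cover $E$. Define
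$$h^*(f,\eps)=\lim_{\varsigma\to0}\limsup_{N\to\infty}\frac1N\log\sup_{x\in M}{\rm cov}_N\big(B_N(x,\eps),\varsigma\big).$$
Let $\mu$ be ergodic. Suppose that, for all large $T$, some set of measure larger than $1/2$ is covered by $e^{bT}$ sets of $d_{[0,T]}$-diameter at most $\eps$. Then Katok's entropy formula \cite{Kat80} gives
\begin{equation}\label{eq:Katok}
h_\mu(f)\le b+h^*(f,\eps).
\end{equation}

Following \cite{BCS25}, $f$ is \emph{SPR} if there is $\chi>0$ with the following property. For each $\eps>0$ there are a $(\chi,\eps)$-Pesin block and numbers $h_0<h_{\rm top}(f)$, $\tau>0$, such that every ergodic measure with entropy larger than $h_0$ gives mass larger than $\tau$ to the block. We only use the following criterion.

\begin{Theorem}[{\cite[Theorem B]{BCS25}}]\label{Thm:criterion}
Let $f$ be a $C^r$ diffeomorphism of a closed surface, with $r>1$ and $h_{\rm top}(f)>0$. Then $f$ is SPR if and only if there is $\chi>0$ such that, for every sequence of ergodic measures $\mu_k\to\mu$ with $h_{\mu_k}(f)\to h_{\rm top}(f)$:
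\begin{itemize}
\item[(C1)] $\lambda^-(x)<-\chi$ and $\lambda^+(x)>\chi$ for $\mu$-almost every $x$;
\item[(C2)] $\lambda^\pm(\mu_k)\to\lambda^\pm(\mu)$.
\end{itemize}
\end{Theorem}

\subsection{Covering almost isotropic sets}

Let $\varpi$ be the standard symplectic form on $\RR^{2\nu}$, and let $\pr$ be the projection onto the first $2\nu$ coordinates.

\begin{Lemma}\label{Lem:cover}
There is an absolute constant $c_0\ge1$ with the following property. Let $p\ge2$ and $0<\eta<1$. Let $\widehat Z\subset\RR^{p'}$, with $2\nu\le p'\le p$, be a smooth submanifold defined by at most $p$ polynomial equations of degree at most $p$. Put $Z=\widehat Z\cap[-1,1]^{p'}$, and assume that
$$|\varpi(\pr v,\pr v')|\le\eta^{4\nu}\qquad\text{for all }z\in Z\text{ and all unit vectors }v,v'\in T_z\widehat Z.$$
Then $\pr Z$ is covered by $\exp(p^{c_0})\,\eta^{-\nu}$ cubes of side $\eta$.
\end{Lemma}

\begin{proof}
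Consider a set defined by a formula with at most two quantifier blocks, $O(p)$ variables and $O(p)$ polynomials of degree at most $p$. By quantifier elimination and the bounds on Betti numbers \cite[Chapters 7 and 14]{BPR06}, it has at most $B=\exp(p^{c})$ connected components, where $c$ is absolute.

Put $Y=\pr Z$. For $I\subset\{1,\dots,2\nu\}$, let $\pr_I$ be the corresponding coordinate projection. Suppose first that $\#I=\nu+1$. Let $\Sigma\subset Z$ consist of the lexicographically smallest point of each fiber of $\pr_I$ on $Z$. This set is semi-algebraic, has dimension at most $\nu+1$, and its affine sections have at most $B$ components. Projecting it to all the coordinate $(\nu+1)$-planes gives ${\rm vol}_{\nu+1}(\Sigma)\le4^pB$.

Let $T$ be a $(\nu+1)$-plane tangent to $\Sigma$, and let $s$ be the least singular value of $\pr|_T$. If $s>0$, then $\pr T$ has dimension $\nu+1$ in $\RR^{2\nu}=\mathbb C^\nu$, so it contains a complex line. It thus contains two unit vectors with symplectic product $1$, and their preimages in $T$ have norm at most $1/s$. Hence $s\le\eta^{2\nu}$. The area formula gives ${\rm vol}(\pr_IY)\le4^pB\eta^{2\nu}$. Therefore
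$${\rm vol}(\pr_IY)\le8^pB\eta^{2\nu}\qquad\text{whenever }\#I>\nu.$$

We finish with the classical argument of Vitushkin and Ivanov (see \cite{YC04}). Take a grid of mesh $\eta$ in $\RR^{2\nu}$. If a cube of the grid meets $Y$, then a minimal face meeting $Y$ contains a whole component of the intersection of $Y$ with its affine span. This span is a fiber of some $\pr_I$ over a grid point. Averaging over the translations of the grid, we find one in which at most $2^pB\sum_I{\rm vol}(\pr_IY)\eta^{-\#I}$ cubes meet $Y$. Each term of the sum is at most $8^pB\eta^{-\nu}$.
\end{proof}

We fix $\theta=1/(100c_0)$, and put
$$\eps(n)=\exp(-n^{1-\theta}).$$
From now on, $n$ is a large integer.

\subsection{Tubes and chords}\label{SEC:tubes}

Fix finitely many \emph{charts}: smooth, orientation-preserving, $1$-Lipschitz embeddings $\phi:[-3,3]^2\to M$ such that the sets $\phi([-1,1]^2)$ cover $M$.

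A \emph{tube} of length $N$ is a sequence $\bD=(\phi_i,D_i)_{0\le i\le N}$, where $\phi_i$ is a chart and $D_i\subset[-2,2]^2$ is a closed square parallel to the axes. For $x_i\in D_i$, write $\bar x_i=\phi_i(x_i)$. Given two lines $L,L'\subset\RR^2$, a \emph{chord} of $f$ is a sequence $x\in\prod_iD_i$ such that
$$x_0\in L,\qquad x_N\in L',\qquad f(\bar x_i)=\bar x_{i+1}\quad(0\le i<N).$$
Let $\mathcal N_n(f,\bD,L,L')$ be the largest cardinality of a set of chords that is $e^{-n}$-separated for the distance $\max_i|x_i-x_i'|$. Let $\mathcal L_n$ be the set of horizontal and vertical lines whose constant coordinate lies in $2^{-n}\ZZ\cap[-3,3]$. We write $f_i=\phi_{i+1}^{-1}\circ f\circ\phi_i$.

In a tube with sides at most $\eps(n)$, the dynamics is almost linear for a long time. Let $1\le N\le n$ and $m=\lfloor n^{1-2\theta}\rfloor$. Cut $[0,N]$ at times
$$0=t_0<t_1<\dots<t_d=N,\qquad t_k=km\ \text{ for }k<d,\qquad d=\lceil N/m\rceil\le2n^{2\theta}.$$
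The letter $\sigma$ denotes any quantity of the form $e^{Cm}\eps(n)^\alpha$. Thus $\sigma\le\exp(-\frac\alpha2n^{1-\theta})$, and $\sigma$ absorbs factors $e^{Cm}$.

Given matrices $A_0,\dots,A_{N-1}$ with $\|A_i^{\pm1}\|\le C$, define
$$V=\big\{(u_i)_{0\le i\le N}:\ u_{i+1}=A_iu_i\ \text{ unless }i+1\in\{t_1,\dots,t_{d-1}\}\big\}.$$
This space has dimension $2d$. For a sequence $\xi$, let $\Pi\xi\in V$ agree with $\xi$ at the times $t_0,\dots,t_{d-1}$. If $\ell_i$ are positive numbers with $C^{-1}\le\ell_{i+1}/\ell_i\le C$, then
\begin{equation}\label{eq:linear}
|\xi_{i+1}-A_i\xi_i|\le C\eps(n)^\alpha\ell_i\ \text{ for all }i\quad\Longrightarrow\quad|\xi_i-(\Pi\xi)_i|\le\sigma\ell_i\ \text{ for all }i.
\end{equation}

\section{Tail entropy and the number of chords}

Say that $f$ is \emph{$n$-tame} if
$$\mathcal N_n(f,\bD,L,L')\le\exp(n^{1-\theta})$$
for all $L,L'\in\mathcal L_n$ and all tubes $\bD$ of length $1\le N\le n$ with sides at most $\eps(n)$. The key result of the paper is the following.

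\begin{Proposition}\label{Prop:Key}
Almost surely, $f_\omega$ is $n$-tame for all large $n$.
\end{Proposition}

We deduce Theorems \ref{Thm:tail} and \ref{Thm:volume} from it first, and prove it afterwards.

\subsection{Proof of Theorem \ref{Thm:tail} and Theorem \ref{Thm:volume}}

\begin{Lemma}\label{Lem:tame}
There is a constant $C_1$ such that the following holds if $n$ is large, $f=f_\omega$ is $n$-tame, $N\le n/C_1$ and $x\in M$.
\begin{enumerate}
\item[(1)] If $e^{-n/2}\le\varsigma\le\eps(n)^2$, then ${\rm cov}_N\big(B_N(x,\eps(n)^2),\varsigma\big)\le\varsigma^{-2}\exp(2n^{1-\theta})$.
\item[(2)] If $\gamma=\phi(L\cap[-\frac32,\frac32]^2)$ for a chart $\phi$ and a line $L\in\mathcal L_n$, then $f^N\big(\gamma\cap B_N(x,\eps(n)^2)\big)$ has length at most $\exp(2n^{1-\theta})$. The same holds for $f^{-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a tube with sides $\eps(n)$ centered on the orbit of $x$.

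(1) Use a dyadic grid with mesh between $\varsigma/20$ and $\varsigma/10$. Let $y$ belong to a maximal $\varsigma$-separated subset of the Bowen ball. Choose grid squares $Q_i\subset D_i$ with $f^i(y)\in\phi_i(Q_i)$. The compact set $E=\bigcap_if^{-i}\phi_i(Q_i)$ has a boundary point, whose orbit lies on a side of some $Q_i$. Move along this side towards a corner, as far as possible in $E$. We reach $y'\in E$ whose orbit either passes through a grid vertex, or lies on grid lines at two different times. In the second case it gives a chord between these two times.

The points $y'$ are $\varsigma/2$-separated. If $C_1$ is large, their orbits are therefore $e^{-n}$-separated at every single time. So there are at most $Cn^2\varsigma^{-2}\exp(n^{1-\theta})$ of them.

(2) We may assume $N\ge1$, and take $\phi$ as the first chart of the tube. Cut $L$ into segments of length $e^{-n/2}$, and keep those that meet the Bowen ball. If $C_1$ is large, each of them stays in the tube, and its image is an almost straight arc of length $l\ge10\cdot2^{-n}$. This image meets at least $2^nl/4$ lines of $\mathcal L_n$.

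Non-adjacent segments give separated chords. So each line of $\mathcal L_n$ meets at most $2\exp(n^{1-\theta})$ images. Since $\#\mathcal L_n\le14\cdot2^n$, the bound follows. The definition of tameness is symmetric in time, so the same proof applies to $f^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:tail}]
Let $f$ be $n$-tame for all $n\ge n_0$. Cut $[0,k]$ into intervals of length $\lfloor n/C_1\rfloor$, and apply Lemma \ref{Lem:tame}(1) to each of them with $\varsigma=\eps(2n)^2/2$. This gives
$${\rm cov}_k\big(B_k(x,\eps(n)^2),\eps(2n)^2\big)\le\exp\big(Cn^{1-\theta}(1+k/n)\big).$$
Multiplying these bounds, we obtain for every $n=2^ln_0$
\begin{equation}\label{eq:chain}
{\rm cov}_k\big(B_k(x,\eps(n_0)^2),\eps(n)^2\big)\le\exp\big(Ckn_0^{-\theta}+Cn^{1-\theta}\big).
\end{equation}
Hence $h^*(f,\eps(n_0)^2)\le Cn_0^{-\theta}$ for all large $n_0$, which proves the theorem.
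\end{proof}

We record a consequence. Write $h=h_{\rm top}(f)$ and fix $K\ge1$. Start from a cover of $M$ by Bowen balls of radius $\eps(n_0)^2$. Refine it by \eqref{eq:chain} up to an index comparable to $4C_1Kn$, then by Lemma \ref{Lem:tame}(1) if necessary. Since $n_0$ is arbitrary, we get
\begin{equation}\label{eq:count}
{\rm cov}_k(M,\varsigma)\le\varsigma^{-2}e^{hk+o(n)}\qquad\text{uniformly for }k\le Kn,\quad e^{-n}\le\varsigma\le1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:volume}]
The lower bound on the growth of the integral is Przytycki's inequality \cite{Prz80}, because $\int|\det Df^N|$ is constant. For the upper bound, let $n=C'N$ with $C'\ge C_1$ a large integer. Then $Df^N$ is almost constant on each square of side $2^{-n}$. So $\int\|Df^N\|$ is at most $C$ times the largest length of $f^N(\gamma)$, for $\gamma$ as in Lemma \ref{Lem:tame}(2). By that lemma and \eqref{eq:count} with $\varsigma=\eps(n)^2$, this length is at most $e^{hN+o(N)}$.
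\end{proof}

\subsection{Proof of Proposition \ref{Prop:Key}}

Let $\bD$ be a tube with sides $\eps_i$. Let $\widehat D_i$ be the $5\eps_i$-neighborhood of $\phi_i(D_i)$ in $\RR^3$, and put
$$I(\bD)=\{a:\ S_a\subset\widehat D_i\text{ for some }i\}.$$
Proposition \ref{Prop:Key} will follow from a first moment bound that uses only these local coefficients.

\begin{Proposition}\label{Prop:moment}
Let $n$ be large, let $\bD$ be a tube of length $1\le N\le n$ with sides at most $\eps(n)$, and let $L,L'$ be lines. For any fixed values of the coefficients outside $I(\bD)$,
$$\mathbb E\,\mathcal N_n(f_\omega,\bD,L,L')\le\exp(n^{2/3}).$$
\end{Proposition}

\begin{proof}[Proof of Proposition \ref{Prop:Key}]
Suppose that $f=f_\omega$ is not $n$-tame. Let $\mathcal X$ be a set of more than $\exp(n^{1-\theta})$ separated chords, for some $\bD,L,L'$. We will find $n^4$ disjoint tubes, each containing many chords.

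\smallskip\noindent\emph{A well spread subset.}
For $\mathcal Y\subset\mathcal X$ with at least two elements, let $\Delta_i(\mathcal Y)=\diam\{x_i:x\in\mathcal Y\}$. Then $e^{-Cn}\le\Delta_i\le2\eps(n)$ and $\Delta_{i\pm1}\le C\Delta_i$. Choose $\mathcal Y$ maximizing
$$\log\#\mathcal Y+\frac{n^{-2\theta}}{N+1}\sum_{i=0}^N\log\frac1{\Delta_i(\mathcal Y)},$$
and write $\Delta_i=\Delta_i(\mathcal Y)$. Comparing with $\mathcal X$ gives $\log\#\mathcal Y\ge n^{1-\theta}-Cn^{1-2\theta}$.

Put $\lambda=\exp(-n^{9/10})$. Fix $i$ and a ball of radius $100\lambda\Delta_i$ in $\RR^3$. Let $\mathcal Y'$ be the set of $x\in\mathcal Y$ with $\bar x_i$ in this ball. Then $\Delta_{i'}(\mathcal Y')\le\sqrt\lambda\,\Delta_{i'}$ whenever $|i'-i|\le n^{9/10}/C$. These indices form a proportion at least $n^{-1/10}/C$ of $[0,N]$. By maximality (or trivially, if $\#\mathcal Y'\le1$),
\begin{equation}\label{eq:spread}
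\#\mathcal Y'\le e^{-\sqrt n}\,\#\mathcal Y.
\end{equation}

\smallskip\noindent\emph{Smaller tubes.}
Pick $z\in\mathcal Y$, and put $A_i=D_{z_i}f_i$. Round the numbers $\Delta_i$ and the entries of $z_i$ and $A_i$ to multiples of $e^{-n^2}$. By \eqref{eq:linear}, every $x\in\mathcal Y$ satisfies $x_i=z_i+u_i+O(\sigma\Delta_i)$ for some $u\in V$ with $|u_i|\le2\Delta_i$.

Take a $\lambda/4$-net of this set of vectors $u$, for the norm $\max_i|u_i|/\Delta_i$. Since $\sigma\ll\lambda$, it gives a family $\mathcal F$ of tubes with sides $\lambda\Delta_i$ that covers $\mathcal Y$. (Squares are translated into $[-2,2]^2$ if necessary.) Moreover,
$$\#\mathcal F\le(20/\lambda)^{2d}\le\exp(5n^{0.92}).$$
The triple $(\mathcal F,L,L')$ is determined by $N$, the charts, the lines and the rounded data. It therefore belongs to a list of $\exp(Cn^3)$ triples that does not depend on $\omega$.

Call a tube $\bD'\in\mathcal F$ \emph{heavy} if $\mathcal N_n(f,\bD',L,L')\ge\exp(n^{1-\theta}/2)$. At least half of the elements of $\mathcal Y$ lie in heavy tubes. Choose $n^4$ of these elements independently at random. By \eqref{eq:spread}, with positive probability any two of them satisfy
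$$|\bar x_i-\bar x'_{i'}|>20\lambda\max\{\Delta_i,\Delta_{i'}\}\qquad\text{for all }i,i'.$$
So $\mathcal F$ contains $n^4$ heavy tubes whose sets $\bigcup_i\widehat D_i$ are pairwise disjoint.

\smallskip\noindent\emph{Independence.}
Fix a triple of the list, and $n^4$ tubes of $\mathcal F$ that are disjoint in this sense. Condition on the coefficients outside all their sets $I(\bD')$. The events that these tubes are heavy are then independent. By Proposition \ref{Prop:moment} and Markov's inequality, the probability that $f_\omega$ is not $n$-tame is at most
$$\exp(Cn^3)\cdot\exp\big(5n^{0.92}+n^{2/3}-\tfrac12n^{1-\theta}\big)^{n^4}\le e^{-n}.$$
The Borel-Cantelli lemma completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:moment}}

Write $\eps=\eps(n)$ and $I=I(\bD)$. All the maps $f$ in this subsection have the prescribed coefficients outside $I$. We may assume that one of them has a chord. Then all the maps $f_i$ are defined near $D_i$. Since $\delta_a\le2\eps$ for $a\in I$, \eqref{eq:bumps} gives fixed matrices $A_i$ such that
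$$Df_i=A_i+O(\eps^\alpha)\quad\text{on }D_i,\ \text{ for all these }f.$$
The charts and $f$ preserve the orientation, so $\det A_i>0$. Let $V$ be the space of Section \ref{SEC:tubes}, and put
$$J_i=\det(A_{i-1}\cdots A_0),\qquad b_i=J_i^{1/(r+1)},\qquad\|u\|=\max_{0\le i<N}\frac{|u_i|}{b_i}.$$
The weights satisfy $b_i\cdot b_i^{\,r}/J_i=1$. So the area spanned by a displacement of size $b_i$ and a remainder of size $b_i^{\,r}$, transported to time $0$, does not depend on $i$.

\subsubsection{Revealing the coefficients scale by scale}

Let $C_0\ge2$ be a large constant, and put
$$\eta=e^{-\sqrt n},\qquad\zeta=\eta^{10d},\qquad\rho_s=e^{C_0n}\eta^s,\qquad s_*=\lceil3C_0\sqrt n\,\rceil.$$
Then $\sigma\le\zeta$, $\rho_0b_i\ge10$ and $\rho_{s_*}b_i\le e^{-2n}$.

Let $y\in\prod_iD_i$. An index $a\in I$ is \emph{revealed} at $(s,y)$ if
$$B(\bar y_i,2\rho_sb_i)\subset B(c_a,10\delta_a)\qquad\text{for some }i<N,$$
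where the balls are in $\RR^3$. Otherwise it is \emph{hidden}. Nothing is revealed for $s=0$. The triangle inequality gives two facts.
\begin{itemize}
\item If $\|y'-y\|\le\rho_s$, then every index revealed at $(s,y)$ is revealed at $(s+1,y')$.
\item If $a$ is hidden at $(s,y)$ and $S_a$ meets $B(\bar y_i,\rho_sb_i)$, with $i<N$, then $\delta_a\le\rho_sb_i$.
\end{itemize}
A \emph{state} of level $s$ consists of a point $y$ and of values of the coefficients revealed at $(s,y)$. A map is \emph{compatible} with the state if it has these coefficients.

\subsubsection{The type of a chord}

Let $G_i:\RR^2\to\RR^3$ be the derivative of $\phi_i$ at the center of $D_i$. We consider two kinds of linear forms $\varphi$ on $V$. Each has norm at most $2$, and has a \emph{scale} $\rho_\varphi(x)$ that depends on $x\in\prod_iD_i$.
\begin{itemize}
\item For $i<i'<N$: the three coordinates of $(G_iu_i-G_{i'}u_{i'})/\max\{b_i,b_{i'}\}$, with scale $|\bar x_i-\bar x_{i'}|/\max\{b_i,b_{i'}\}$.
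\item For $i<N$: the two coordinates of $u_i/b_i$, with scale $\eps_i/b_i$.
\end{itemize}
The first kind records close returns, and the second records the size of the tube.

Go through these forms in order of increasing scale, breaking ties in a fixed way. \emph{Select} a form if its norm on the common kernel of the previously selected forms is larger than $n^{-2}$. At most $2d$ forms are selected. The \emph{type} of $x$ is the ordered list of the selected forms, together with the set $\{0\le s\le s_*+10d:\rho_\varphi(x)\le\rho_s\}$ for each of them. There are at most $n^{Cd}$ types. We fix one, and consider only chords of this type.

A level $s$ is \emph{good} if every selected form with scale at most $\rho_s$ has scale at most $\zeta\rho_s$. This depends only on the type, and at most $20d^2$ levels are not good.

Let $\varphi_1,\varphi_2,\dots$ be the selected forms with scale at most $\rho_s$. Let $V_0$ be their common kernel, and $\nu=\dim V_0$. By construction, for every $x$ of the given type,
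\begin{equation}\label{eq:slaved}
\rho_\varphi(x)\le\rho_s\quad\Longrightarrow\quad|\varphi(u)|\le n^{-2}\|u\|\quad\text{for all }u\in V_0.
\end{equation}
Projecting successively onto $\ker\varphi_1$, $\ker\varphi_1\cap\ker\varphi_2$, and so on, we also get
\begin{equation}\label{eq:dist}
{\rm dist}(u,V_0)\le n^{Cd}\max_l|\varphi_l(u)|\qquad\text{for all }u\in V.
\end{equation}

\subsubsection{Reduction to one step}

Fix a state of level $s<s_*$, with point $y$. Write $\rho=\rho_s$ and $\ell_i=\min\{\rho b_i,\eps\}$. Let $X$ be the set of all $x$ with $\|x-y\|\le\rho$ that are chords, of the given type, of \emph{some} compatible map. Choose a maximal $\eta\rho$-separated subset of $X$, and call its elements the \emph{children}.

Each child $y'$, with the coefficients revealed at $(s+1,y')$, is a random state of level $s+1$. Call $y'$ \emph{alive} if some map compatible with this new state has a chord $x\in X$ with $\|x-y'\|\le\eta\rho$.

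\begin{Lemma}\label{Lem:step}
There are at most $(C/\eta)^{2d}$ children. If $s$ is good, the expected number of children that are alive is at most $\exp(n^{1/10})$.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{Prop:moment}, assuming Lemma \ref{Lem:step}]
For a state of level $s$, consider the largest number of $e^{-n}$-separated chords of $f_\omega$, of the given type, within $\rho_s$ of its point. Let $E_s$ be the supremum over states of the conditional expectation of this number. Then $E_{s_*}\le1$.

Whether a child is alive depends only on the coefficients revealed for that child. Conditioning on them gives $E_s\le\exp(n^{1/10})E_{s+1}$ if $s$ is good, and $E_s\le(C/\eta)^{2d}E_{s+1}$ in all cases. Summing over the types, we obtain
$$\mathbb E\,\mathcal N_n\le n^{Cd}\exp(s_*n^{1/10})\,(C/\eta)^{40d^3}\le\exp(n^{2/3}).\qedhere$$
\end{proof}

The rest of this section proves Lemma \ref{Lem:step}. We may assume $X\neq\emptyset$, and we fix $z\in X$. Let $g=\pi\circ F_g$ be the compatible map whose hidden coefficients are zero. Let $T_i(\xi)$ be the Taylor polynomial of degree $\lceil r\rceil-1$ of $g_i(z_i+\xi)-g_i(z_i)$.

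For $x\in X$, put $\xi=x-z$, so that $|\xi_i|\le C\ell_i$. If $x$ is a chord of the compatible map $f$, then \eqref{eq:bumps} and Taylor's formula give
\begin{equation}\label{eq:remainder}
\xi_{i+1}=T_i(\xi_i)+R_i,\qquad R_i=f_i(x_i)-z_{i+1}-T_i(x_i-z_i)=O(\ell_i^{\,r}).
\end{equation}
Put $w(x)=\Pi\xi/\rho\in V$. By \eqref{eq:linear}, $|\xi_i-\rho w_i(x)|\le\sigma\ell_i$. So the images of the children under $w$ are $\eta/2$-separated in the ball of radius $3$ of $V$. This proves the first assertion of the lemma.

Assume from now on that $s$ is good. For both $x$ and $z$, the scale of each $\varphi_l$ is at most $\zeta\rho$. Since $\bar x_i-\bar z_i=\rho G_iw_i(x)+O(\sigma\ell_i)$, it follows that
\begin{equation}\label{eq:tight}
|\varphi_l(w(x))|\le C\zeta\qquad\text{for all }x\in X.
\end{equation}

\subsubsection{The chords lie in an almost isotropic set}

Write $A_{t,i}=A_{i-1}\cdots A_t$. For $k<d$, let $P_k$ be the Taylor polynomial at $0$, of degree $\lceil r\rceil+1$, of $T_{t_{k+1}-1}\circ\dots\circ T_{t_k}$. For $x\in X$, define $e_k(x)\in\RR^2$ by
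\begin{equation}\label{eq:block}
\xi_{t_{k+1}}=P_k(\xi_{t_k})+A_{t_k,t_{k+1}}e_k .
\end{equation}
Within a block, on a ball of radius $e^{Cm}\eps$, a composition $T_{i'-1}\circ\dots\circ T_i$ has derivative $A_{i,i'}({\rm Id}+O(\sigma))$. Its derivatives of order at most $\lceil r\rceil+2$ are bounded by $e^{Cm}$. Inserting the remainders \eqref{eq:remainder} one at a time, we get
$$e_k(x)=\sum_{t_k\le i<t_{k+1}}A_{t_k,i+1}^{-1}R_i+O(\sigma\ell_{t_k}^{\,r}).$$
In particular, $|e_k(x)|\le e^{C_2m}\ell_{t_k}^{\,r}$ for some constant $C_2$.

For $e\in(\RR^2)^d$ and $u\in V$, define
$$\langle e,u\rangle=\rho^{-r}\sum_{k<d}\frac{\det(u_{t_k},e_k)}{J_{t_k}}.$$
For $x\in X$ and $\|u\|\le1$, the choice of the weights gives
\begin{equation}\label{eq:pairing}
\langle e(x),u\rangle=\rho^{-r}\sum_{i<N}\frac{\det(A_iu_i,R_i)}{J_{i+1}}+O(\sigma)=O(n).
\end{equation}
Choose an Auerbach basis $u^1,\dots,u^\nu$ of $V_0$, that is, a basis of unit vectors whose coordinate forms $q_1,\dots,q_\nu$ have norm one. Extend the $q_l$ to forms of norm one on $V$.

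\begin{Lemma}\label{Lem:cubes}
The set $\big\{\big(q_l(w(x)),\langle e(x),u^l\rangle\big)_{l\le\nu}:x\in X\big\}\subset\RR^{2\nu}$ is covered by $\exp(n^{1/20})\,\eta^{-\nu}$ cubes of side $n^2\eta$.
\end{Lemma}

\begin{proof}
For $(w,e)\in V\times(\RR^2)^d$, put $\xi_{t_k}=\rho w_{t_k}$ for $k<d$, and define $\xi_N$ by the last equation \eqref{eq:block}. Let $\widehat Z$ be the set where the other equations \eqref{eq:block} hold, $z_0+\xi_0\in L$ and $z_N+\xi_N\in L'$. It is a smooth algebraic manifold, and it contains $(w(x),e(x))$ for all $x\in X$.

Embed $V\times(\RR^2)^d$ in $\RR^{p'}$, with $p'\le12d$, by the following linear forms, all divided by $n^2$:
\begin{itemize}
\item $q_l(w)$ and $\langle e,u^l\rangle$ for $l\le\nu$, which are the first $2\nu$ coordinates;
\item the forms $\varphi_l(w)/\zeta$, and $\langle e,v\rangle$ for $v$ in an Auerbach basis of $V$;
\item the coordinates of $\rho w_{t_k}/\ell_{t_k}$ and of $e_k/(e^{C_2m}\ell_{t_k}^{\,r})$, for $k<d$.
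\end{itemize}
By \eqref{eq:tight} and \eqref{eq:pairing}, the points $(w(x),e(x))$ lie in $Z=\widehat Z\cap[-1,1]^{p'}$.

Let $(u,\dot e)$ and $(u',\dot e')$ be tangent to $\widehat Z$ at a point of $Z$, and of norm one in $\RR^{p'}$. Let $U_k,U_k'$ be the corresponding variations of $\xi_{t_k}$. For $k<d$ we have $|U_k|\le2n^2\ell_{t_k}$ and $|\dot e_k|\le e^{Cm}\ell_{t_k}^{\,r}$, and likewise with primes. The derivative of $P_k$ at this point is $H_k=A_{t_k,t_{k+1}}({\rm Id}+O(\sigma))$. Differentiating \eqref{eq:block} gives
$$\frac{\det(U_{k+1},U'_{k+1})}{\det H_k}=\det(U_k,U_k')+\det(U_k,\dot e_k')-\det(U_k',\dot e_k)+O(\sigma\ell_{t_k}^{\,r+1}).$$
Divide by $\det(H_{k-1}\cdots H_0)=J_{t_k}(1+O(\sigma))$ and sum over $k$. The boundary terms vanish, since $U_0,U_0'$ are parallel to $L$ and $U_d,U_d'$ are parallel to $L'$. Using $\ell_{t_k}^{\,r+1}\le\rho^{r+1}J_{t_k}$, we obtain
$$\langle\dot e',u\rangle-\langle\dot e,u'\rangle=O(\sigma).$$
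By \eqref{eq:dist}, the vector $u-\sum_lq_l(u)u^l$ has norm at most $n^{Cd}\zeta$, and likewise for $u'$. The forms $\langle\dot e,\cdot\rangle$ and $\langle\dot e',\cdot\rangle$ have norm at most $2dn^2$. Therefore
$$\Big|\sum_{l\le\nu}\big(q_l(u)\langle\dot e',u^l\rangle-q_l(u')\langle\dot e,u^l\rangle\big)\Big|\le n^{Cd}\zeta\le\eta^{8d}\le\eta^{4\nu}.$$
Lemma \ref{Lem:cover} applies with $p\le Cd$, and $p^{c_0}\le n^{1/20}$.
\end{proof}

\subsubsection{The new coefficients move the equations}

Fix a child $y'$. Call an index \emph{new} if it is hidden at $(s,y)$ and revealed at $(s+1,y')$. Let $W'$ be the sum of the new terms of $W_\omega$.

Suppose that $y'$ is alive, as witnessed by a map $f$ and a chord $x$. By \eqref{eq:bumps}, the terms that are still hidden change $f_i(x_i)$ by $O((\eta\rho b_i)^r)$. Once they are removed, the function $f_i-T_i(\cdot-z_i)$ has derivative $O(\ell_i^{\,r-1})$ on the segment from $x_i$ to $y_i'$. Let $\Xi_i$ be the derivative of $\phi_{i+1}^{-1}\circ\pi$ at $F_g(\bar y_i')$. Since $W'(\bar y_i')=O(\ell_i^{\,r})$, we get
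$$R_i=g_i(y_i')-z_{i+1}-T_i(y_i'-z_i)+\Xi_iW'(\bar y_i')+O\big(\eta(\rho b_i)^r\big).$$
By \eqref{eq:pairing}, there are numbers $\kappa_l$, depending only on the state and on $y'$, such that
\begin{equation}\label{eq:affine}
\langle e(x),u^l\rangle=\kappa_l+\mathcal M_{u^l}(\omega)+O(n\eta),\qquad
\mathcal M_u(\omega):=\rho^{-r}\sum_{i<N}\frac{\det\big(A_iu_i,\Xi_iW'(\bar y_i')\big)}{J_{i+1}}.
\end{equation}
Here $\mathcal M_u$ is a linear form in the new coefficients.

For each $i<N$ with $\rho b_i<\eps_i$, fix an index $a(i)$ such that
$$\frac{\rho b_i}{2n}<\delta_{a(i)}\le\frac{\rho b_i}{n},\qquad|c_{a(i)}-\bar y_i'|\le\delta_{a(i)}.$$
It belongs to $I$, it is revealed at $(s+1,y')$, and $j_{a(i)}\le Cn$.

\begin{Lemma}\label{Lem:positive}
Let $u\in V_0$ with $\|u\|=1$, and let $i<N$ satisfy $|u_i|=b_i$. Then $a(i)$ is defined and new, and the gradient of $\mathcal M_u$ with respect to $\omega_{a(i)}$ has norm at least $n^{-C}$.
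\end{Lemma}

\begin{proof}
One coordinate of $u_i/b_i$ has absolute value at least $1/2$. By \eqref{eq:slaved}, $\eps_i>\rho b_i$. So $a=a(i)$ is defined.

Call $i'<N$ \emph{near} if $|\bar y'_{i'}-\bar y_i'|\le\rho b_i$. Since $y'$ has the given type, \eqref{eq:slaved} shows that $|G_{i'}u_{i'}-G_iu_i|\le2n^{-2}\max\{b_i,b_{i'}\}$ for near $i'$. As $|G_iu_i|\ge b_i/C$ and $|G_{i'}u_{i'}|\le b_{i'}$, this gives
\begin{equation}\label{eq:near}
b_{i'}\ge b_i/C,\qquad|G_{i'}u_{i'}-G_iu_i|\le Cn^{-2}b_{i'}.
\end{equation}
If $a$ were revealed at $(s,y)$ through an index $i'$, then $i'$ would be near and $\rho b_{i'}\le5\delta_a\le5\rho b_i/n$. This contradicts \eqref{eq:near}. So $a$ is new.

The derivative of $\mathcal M_u$ with respect to $\omega_a$, in a direction $v\in\RR^3$, is
\begin{equation}\label{eq:derivative}
j_a^{-2}\Big(\frac{\delta_a}\rho\Big)^r\sum_{i'}\psi_a(\bar y'_{i'})\,\frac{\det(A_{i'}u_{i'},\Xi_{i'}v)}{J_{i'+1}},
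\end{equation}
and only near indices contribute. For $p\in M$ and $v',v\in\RR^3$, put
$$\beta_p(v',v)={\rm area}\big(D_pg\,(D_p\pi\,v'),\ D_{F_g(p)}\pi\,v\big),$$
where ${\rm area}$ is the area form of $M$. This bilinear form is $\alpha$-H\"older in $p$. Choose a unit vector $v$ such that $\beta:=\beta_{\bar y_i'}(G_iu_i,v)\ge b_i/C$.

The charts preserve the orientation. So there are numbers $\gamma_{i'}\in[C^{-1},C]$ such that, for near $i'$,
$$\det(A_{i'}u_{i'},\Xi_{i'}v)=\gamma_{i'}\,\beta_{\bar y'_{i'}}(G_{i'}u_{i'},v)+O(\eps^\alpha b_{i'})=\gamma_{i'}\,\beta+O(n^{-2}b_{i'}).$$
Since $J_{i'+1}>0$ and $\psi_a\ge0$, all the main terms in \eqref{eq:derivative} are non-negative. The one with $i'=i$ is at least $b_i^{-r}/C$. By \eqref{eq:near}, each error term is $O(n^{-2}b_{i'}^{-r})=O(n^{-2}b_i^{-r})$, and there are at most $n$ of them. So the sum is at least $b_i^{-r}/C$, and \eqref{eq:derivative} is at least $n^{-C}$.
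\end{proof}

\subsubsection{End of the proof of Lemma \ref{Lem:step}}

Consider the matrix of $(\mathcal M_{u^l})_{l\le\nu}$ with respect to the coordinates of the new coefficients $\omega_{a(i)}$. It has $\nu$ rows and at most $3n$ columns. By Lemma \ref{Lem:positive}, its $\nu$ singular values are at least $n^{-C}$. By the Cauchy-Binet formula, it has a $\nu\times\nu$ minor of absolute value at least $n^{-C\nu}$.

Now fix a cube of Lemma \ref{Lem:cubes}, and suppose that $y'$ is alive with a witness $x$ in this cube. By \eqref{eq:affine}, the vector $(\mathcal M_{u^l}(\omega))_l$ lies in a fixed cube of side $Cn^2\eta$. Conditioning on the variables outside the minor shows that this has probability at most $(n^C\eta)^\nu$.

Moreover, the cube determines the numbers $q_l(w(y'))$ up to $Cn^2\eta$. By \eqref{eq:dist} and \eqref{eq:tight}, it determines $w(y')$ up to $n^C\eta$. So at most $n^{Cd}$ children can have a witness in a given cube. The expected number of children that are alive is therefore at most
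$$\exp(n^{1/20})\,\eta^{-\nu}\cdot n^{Cd}\cdot(n^C\eta)^\nu\le\exp(n^{1/10}).$$
This proves Lemma \ref{Lem:step}, and with it Propositions \ref{Prop:moment} and \ref{Prop:Key}. \qed

\section{Proof of Theorem \ref{Thm:SPR}: the SPR property}

In this section $f=f_\omega$, $h=h_{\rm top}(f)>0$, and $x_t=f^t(x)$ for $x\in M$. Let
$$\mathcal C_n=\big\{x\in M:\ \|D_xf^n\|\,\|(D_xf^n)^{-1}\|\le n^3\big\}.$$
Given an integer $K\ge2$, the \emph{window} is the interval $[-Kn,(K+1)n]$. A sequence of sets $E_n\subset M$ is \emph{deficient} if there is $\kappa>0$ with the following property. For every $\eps>0$ and all large $n$, the set $E_n$ is covered by $e^{h(2K+1)n-\kappa n}$ sets that have diameter at most $\eps$ at all times of the window. Finite unions of deficient sequences are deficient.

\begin{Proposition}\label{Prop:conformal}
Almost surely, if $h>0$, there is $K$ such that $(\mathcal C_n)$ is deficient.
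\end{Proposition}

\subsection{Continuity of the Lyapunov exponents}

\begin{Lemma}\label{Lem:drop}
Let $f$ satisfy the conclusions of Theorem \ref{Thm:tail} and Proposition \ref{Prop:conformal}. For each $\beta>0$ there are $n_0$ and $h_0<h$ such that every ergodic measure $\mu$ with $\mu\big(\bigcup_{n\ge n_0}f^n(\mathcal C_n)\big)\ge\beta$ has entropy at most $h_0$.
\end{Lemma}

\begin{proof}
Put $\kappa'=\kappa/(2K+2)$ and $\gamma=\kappa'\beta/100$. Choose $\eps$ with $h^*(f,\eps)\le\gamma$. Choose $C_\eps$ such that, for each $l$, the surface is covered by $C_\eps e^{(h+\gamma)l}$ sets of $d_{[0,l]}$-diameter at most $\eps$.

By the ergodic theorem, for large $T$ there is a set of measure larger than $1/2$ of points $x$ with the following property. For more than $\beta T/2$ times $t$, there is $n\ge n_0$ such that $x_{t-n}\in\mathcal C_n$ and $[t-(K+1)n,t+Kn]\subset[0,T]$. By the Vitali lemma, some disjoint subfamily of these intervals has total length at least $\beta T/6$.

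If $n_0$ is large, there are at most $e^{\gamma T}$ possible subfamilies, and $C_\eps^{1+T/n_0}\le e^{\gamma T}$. We use Proposition \ref{Prop:conformal} on the selected intervals, and the cover above on the gaps. Our set is then covered by $\exp\big((h+3\gamma-\kappa'\beta/6)T\big)$ sets of $d_{[0,T]}$-diameter at most $\eps$. By \eqref{eq:Katok}, we can take $h_0=h+4\gamma-\kappa'\beta/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:SPR}]
We check the criterion of Theorem \ref{Thm:criterion}. Let $\mu_k\to\mu$, with $\mu_k$ ergodic and $h_{\mu_k}(f)\to h$. By Theorem \ref{Thm:tail}, entropy is upper semi-continuous. So $\mu$ and almost all its ergodic components are MMEs. Ruelle's inequality gives (C1) with $\chi=h/2$.

Lift $\mu_k$ to the measure $\hat\mu_k$ on the projective tangent bundle carried by $E^u$. Pass to any subsequence along which $\hat\mu_k\to\hat\mu$. The limit is an invariant lift of $\mu$, so it is carried by $E^u\cup E^s$. If it is carried by $E^u$, then $\lambda^+(\mu_k)\to\lambda^+(\mu)$. This gives (C2), since $\lambda^++\lambda^-$ is the integral of a continuous function. Suppose instead that $\hat\mu(E^s)>0$.

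For a unit vector $v\in T_xM$ and $j\in\ZZ$, put
$$\Phi_j(x,v)=\log\frac{|D_xf^jv|^2}{\det D_xf^j},\qquad O_q=\{\Phi_{-j}>0\text{ for }1\le j\le q\}.$$
On $E^s$ we have $\Phi_{-j}\to+\infty$, so the sequence $(\Phi_{-j})_{j\ge0}$ has a last minimum. By invariance, $\hat\mu(\bigcap_qO_q)=:2\beta>0$. Take $n_0$ large, as in Lemma \ref{Lem:drop}. Since $O_{n_0}$ is open, $\hat\mu_k(O_{n_0})>\beta$ for large $k$.

For $\hat\mu_k$-almost every $(x,v)\in O_{n_0}$, we have $\Phi_{-j}\to-\infty$. Let $n>n_0$ be the least positive integer with $\Phi_{-n}\le0$. Then $\Phi_{-n}\ge-C$, and $\Phi_{-j}\ge\Phi_{-n}$ for $0\le j\le n$.

In orthonormal frames along the orbit of $v$, the derivatives of $f$ are upper triangular. The two diagonal entries of $D_{x_{-n}}f^n$ have ratio $e^{-\Phi_{-n}}\in[1,e^C]$. Its off-diagonal entry, divided by the first diagonal entry, is at most
$$C\sum_{1\le j\le n}e^{\Phi_{-n}-\Phi_{-j}}\le Cn$$
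in absolute value. Hence $x_{-n}\in\mathcal C_n$. By Lemma \ref{Lem:drop}, $h_{\mu_k}(f)\le h_0<h$ for large $k$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:conformal}}

\subsubsection{Choice of the constants}

\begin{Lemma}\label{Lem:monotone}
For each $c_1>0$ there is $\tau>0$ with the following property. If $|g_{j+1}-g_j|\le\log\Lambda$ for $0\le j<n$, then there are an interval $I\subset[0,n]$ with $|I|\ge\tau n$ and a sign such that $\pm(g_j-g_i)\le c_1|I|$ for all $i\le j$ in $I$.
\end{Lemma}

\begin{proof}
Changing the sign, assume that the mean slope of $g$ on $[0,n]$ is non-negative. Suppose that $g$ has mean slope $s\ge0$ on an interval $I$, and drops by more than $c_1|I|$ on a subinterval. On one of the two complementary intervals $I'$, it then increases by at least $s|I'|+c_1|I|/2$. So $|I'|\ge c_1|I|/(2\log\Lambda)$, and the mean slope on $I'$ is at least $s+c_1/2$. This can be repeated at most $2\log\Lambda/c_1$ times.
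\end{proof}

Put $c_1=\alpha h/30$, and take the corresponding $\tau$. Fix a rational number $0<c\le\min\{1,c_1\tau/10\}$ and an integer $K\ge2+240\log\Lambda/(\alpha h)$. Let
$$\rho=\Lambda^{-10n/\alpha},$$
and let $\delta$ be the largest power of $2$ that is at most $e^{-cn/(2r+20)}$.

A \emph{grid curve} is a curve $\phi(L\cap[-\frac32,\frac32]^2)$, where $\phi$ is a chart and $L$ is a horizontal or vertical line with constant coordinate in $\frac\delta2\ZZ$. There are at most $C/\delta$ grid curves. Let $n'=C'n$, where $C'\ge4C_1K$ is a fixed integer. If $f$ is $n'$-tame, Lemma \ref{Lem:tame}(2) gives the following.
\begin{itemize}
\item[$(*)$] Let $|t|\le(2K+1)n$. Consider the part of a grid curve that stays within $3\delta$ of a given orbit between the times $0$ and $t$. Its image under $f^t$ has length at most $\exp(2n'^{\,1-\theta})=e^{o(n)}$.
\end{itemize}

\subsubsection{Recurrent points and fat points}

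Call $x$ \emph{recurrent} if $|x_i-x_k|\le10\delta$ for some $k\in[-1,n]$ and some $i\neq k$ in the window. There is then $\kappa_0\in(0,1)$, independent of $n$, such that $|x_{i+t}-x_{k+t}|\le\sqrt\delta$ for $|t|\le\kappa_0n$.

If $i<k$, the orbit on $[k,k+\kappa_0n]$ is determined, up to $n\sqrt\delta$, by the orbit before $k$. If $i>k$, the orbit on $[k-\kappa_0n,k]$ is likewise determined by the orbit after $k$. There are $O(n^2)$ pairs $(i,k)$. Hence the recurrent points form a deficient sequence.

Call $x$ \emph{fat} if the ball $B(x_{-1},\rho^3)\cap M$ stays within $\delta$ of the orbit of $x$ during $[-Kn,-1]$, or if $B(x_{n+1},\rho^3)\cap M$ does so during $[n+1,(K+1)n]$. On the interval concerned, such points are covered by $C\rho^{-6}\le Ce^{hKn/4}$ sets of diameter $2\delta$. So the fat points also form a deficient sequence.

Suppose that $x$ is not fat. For each $t$, choose a chart $\phi$ with $x_t\in\phi([-1,1]^2)$, and a grid square whose image contains $x_t$. This image has diameter at most $\delta$. Some point of the connected set $B(x_{-1},\rho^3)\cap M$ leaves these squares during $[-Kn,-1]$. So this set contains a point whose orbit stays in the squares during $[-Kn,-1]$ and lies on the boundary of one of them. The same holds in the future. Therefore:
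\begin{itemize}
\item[$(**)$] There are an orbit $x'$ and a time $i\in[-Kn,-1]$ such that $x'_i$ lies on a grid curve and $|x'_t-x_t|\le\delta$ on $[-Kn,-1]$. There are an orbit $x''$ and a time $i'\in[n+1,(K+1)n]$ with the analogous property. Both orbits stay within $\rho^2$ of the orbit of $x$ on $[-1,n+1]$.
\end{itemize}

\subsubsection{Contracted arcs}

For an arc $\Gamma$ placed at time $i$, write $\Gamma_t=f^{t-i}(\Gamma)$. Let $x$ be neither recurrent nor fat. Call $x$ \emph{forward exceptional} if there are times $-Kn\le i\le j<k$, with $i<0\le k\le n$, and an arc $\Gamma$ of a grid curve, placed at time $i$, such that
\begin{equation}\label{eq:exceptional}
\begin{gathered}
\Gamma_t\subset B(x_t,2\delta)\ \text{ for }i\le t\le k,\qquad{\rm dist}(x_k,\Gamma_k)\le\rho^2,\\
\diam\Gamma_k+\rho^2\le2e^{-cn}\diam\Gamma_j .
\end{gathered}
\end{equation}
\emph{Backward exceptional} points are defined by the time reversal $t\mapsto n-t$.

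The contracted part of a curve is very short. It is therefore unlikely to meet a prescribed future.

\begin{Lemma}\label{Lem:exceptional}
Almost surely, for all integers $K\ge2$ and all rational $c\in(0,1]$, the forward and backward exceptional points form a deficient sequence.
\end{Lemma}

\begin{proof}
Fix $K$ and $c$, and consider the forward case. Fix $k\in[0,n]$ and an index $a$ with $\delta_a=\delta$. We treat the points $x$ that satisfy \eqref{eq:exceptional} for this $k$ and have $|x_k-c_a|\le\delta$. There are at most $Cn\delta^{-2}$ pairs $(k,a)$. Since $x$ is not recurrent, $|x_t-c_a|>9\delta$ at all the other times of the window.

Condition on all the coefficients except $\omega_a$. We may assume that $f$ is $n'$-tame for some value of $\omega_a$; by Proposition \ref{Prop:Key}, this is almost surely true for all $a$ once $n$ is large.

Consider the orbit segments on $[-Kn,k]$ that avoid $B(c_a,9\delta)$ before time $k$, and the orbit segments on $[k+1,(K+1)n]$ that avoid this ball. These two sets do not depend on $\omega_a$. Choose, measurably, maximal $\delta$-separated subsets $\mathcal P^-$ and $\mathcal P^+$ of them. A pair $(p,q)\in\mathcal P^-\times\mathcal P^+$ is \emph{marked} if one of our points $x$ is $\delta$-close to both $p$ and $q$.

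Fix a pair $(p,q)$. Orbits that stay within $3\delta$ of $p$ before time $k$, or within $3\delta$ of $q$, avoid $S_a$. So the objects in the next two steps do not depend on $\omega_a$, and $(*)$ applies to them.

\smallskip\noindent\emph{The past.}
Fix $i$, $j$ and a grid curve. Consider its arcs $\Gamma$ that stay within $3\delta$ of $p$ on $[i,k]$ and satisfy the last inequality of \eqref{eq:exceptional}. To each of them attach a ball centered on $\Gamma_k$, of radius $s_\Gamma=\diam\Gamma_k+\rho^2$. By the Vitali lemma, there is a disjoint subfamily whose dilations by $5$ cover all these balls. The corresponding arcs are disjoint, so $(*)$ gives
$$\sum s_\Gamma\le2e^{-cn}\sum\diam\Gamma_j\le e^{-cn+o(n)}.$$
Now sum over $i$, $j$ and the grid curves. The possible positions of $x_k$ are covered by balls whose radii $s$ satisfy $s\ge\rho^2$ and $\sum s\le\delta^{-1}e^{-cn+o(n)}$.

\smallskip\noindent\emph{The future.}
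Let $\Sigma$ be the set of positions, at time $k+1$, of the orbits that lie on a grid curve at some time $i'>k$ of the window and stay within $2\delta$ of $q$ on $[k+1,i']$. By $(**)$, ${\rm dist}(x_{k+1},\Sigma)\le\rho^2$.

Fix $i'$ and the grid curve, and replace $2\delta$ by $3\delta$. Each component of the larger set that meets the smaller one has diameter at least $\delta$ at some time of $[k+1,i']$. By $(*)$, there are at most $e^{o(n)}/\delta$ such components, and their total length at time $k+1$ is at most $e^{o(n)}$. So, for every $s\le1$, the set $\Sigma$ is covered by $e^{o(n)}\delta^{-2}s^{-1}$ balls of radius $s$.

\smallskip\noindent\emph{The probability.}
On $B(c_a,\delta)$ we have $\psi_a=1$. There, $f$ is the composition of a fixed map, the translation by $j_a^{-2}\delta^r\omega_a$, and $\pi$. Given two balls $B,B'$ of radius at most $2s$, the probability that $f(B\cap B(c_a,\delta)\cap M)$ meets $B'$ is thus at most $Cn^4\delta^{-2r}s^2$. Hence $(p,q)$ is marked with probability at most
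$$e^{o(n)}\delta^{-2r-2}\sum s\le e^{o(n)}\,\delta^{-2r-3}e^{-cn}\le\delta^{16}.$$

By Markov's inequality, the proportion of marked pairs exceeds $\delta^8$ with probability at most $\delta^8$. By the Borel-Cantelli lemma, this proportion is almost surely at most $\delta^8$, for all large $n$ and all $(k,a)$. By \eqref{eq:count},
$$\#\mathcal P^-\cdot\#\mathcal P^+\le\delta^{-4}e^{h(2K+1)n+o(n)}.$$
Summing over $(k,a)$, the forward exceptional points are covered by $\delta^2e^{h(2K+1)n+o(n)}$ sets of diameter $2\delta$ on the window. They form a deficient sequence.

In the backward case, take $a$ with $|x_{k-1}-c_a|\le\delta$, and exchange the roles of the past and the future. The estimate for two balls is symmetric, so the same bounds hold.
\end{proof}

\subsubsection{End of the proof of Proposition \ref{Prop:conformal}}

It remains to treat the points $x\in\mathcal C_n$ that are not recurrent, fat or exceptional. By time reversal, we may assume that $\det D_xf^n\le1$. Then $\|D_xf^n\|\le n^{3/2}$.

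Take $x'$ and $i$ from $(**)$. Starting at $x_i'$, grow an arc $\Gamma$ along the grid curve. Stop when $\diam\Gamma_0=\rho$, or when some $\Gamma_t$ with $i\le t\le0$ reaches the boundary of $B(x_t,2\delta)$. In the second case $\diam\Gamma_t\ge\delta$, and \eqref{eq:exceptional} holds with $j=t$ and $k=0$. This is excluded, so $\diam\Gamma_0=\rho$.

The arc then stays within $2\delta$ of the orbit of $x$ up to time $n$. Since $x$ is not exceptional, $\diam\Gamma_k>e^{-cn}\diam\Gamma_j$ for $0\le j<k\le n$.

For $0\le j\le n$, in exponential charts, $f^j$ differs from $D_xf^j$ on $B(x,2\rho)$ by at most $C\Lambda^{3n}\rho^{1+\alpha}=C\Lambda^{-7n}\rho$. Let $\mathcal E\subset T_xM$ be the John ellipse of the convex hull of $\Gamma_0-\Gamma_0$, thickened by $\Lambda^{-2n}\rho$. Let $\Delta_j\ge\Delta_j'$ be the semi-axes of $D_xf^j(\mathcal E)$. Then $\Delta_j$ is comparable to $\diam\Gamma_j$, and $\Delta_n\le n^{3/2}\Delta_0$. It follows that
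\begin{equation}\label{eq:major}
\Delta_j/\Delta_i\le e^{3cn}\qquad\text{for all }i,j\in[0,n].
\end{equation}

Apply Lemma \ref{Lem:monotone} to $\log\Delta_j'$, and let $I$ be the resulting interval. Suppose that $\Delta_j'/\Delta_i'\le e^{c_1|I|}$ for all $i\le j$ in $I$. The other sign is treated in the same way, with $f^{-1}$.

Let $u_j,v_j$ be unit vectors along the major and minor axes at time $j$. By \eqref{eq:major}, the images of $u_j$ within $[0,n]$ have norm at most $e^{3cn}$. Since $Df$ maps each ellipse onto the next one,
$$D_{x_j}f\,v_j=\beta_ju_{j+1}+\gamma_jv_{j+1},\qquad|\beta_j|\le\Lambda,\quad|\gamma_j|\le\Delta'_{j+1}/\Delta'_j.$$
Iterating this relation gives
$$\|D_{x_i}f^{j-i}\|\le Cn\,e^{3cn}e^{c_1|I|}\le G:=e^{2c_1|I|}\qquad\text{for all }i\le j\text{ in }I.$$

Put $R=(nG)^{-3/\alpha}$, and consider an orbit that starts $R$-close to the orbit of $x$ at the beginning of $I$. By induction, its distance to that orbit stays below
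$$GR+CnG(2GR)^{1+\alpha}\le2GR$$
throughout $I$. Note that $2GR\to0$ as $n\to\infty$.

So the points with a given interval $I$ and a given sign are covered, on $I$, by $CR^{-2}\le e^{h|I|/2}$ sets of diameter $o(1)$. We have $|I|\ge\tau n$, and there are $O(n^2)$ intervals. Hence these points form a deficient sequence. This completes the proof of Proposition \ref{Prop:conformal}. \qed

\begin{Remark}[Scope of the method]
{\rm The orientation is used only in Lemma \ref{Lem:positive}. Without it, two passages near the same point can contribute to \eqref{eq:derivative} with opposite signs, and we do not know whether the theorems still hold. We also make no claim in higher dimension, or within the class of area-preserving diffeomorphisms, which the perturbation $W_\omega$ does not preserve.}
\end{Remark}

\end{document}
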